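\documentclass[twocolumn,amsmath,amssymb]{revtex4}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\g}{\mathfrak{g}}

\begin{document}

\title{Force measurement at an arbitrary sampling interval:\\
Drift method vs. Propagator method}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The force on a Brownian particle can be obtained from its position distribution, which requires equilibrium, or from its drift, which requires fast sampling and a correction for the diffusion gradient [Phys. Rev. E \textbf{83}, 041113 (2011)]. Here, we prove that in a bounded sample cell both requirements can be dropped at once. We allow any dimension, any smooth nonconservative force, and an unknown, anisotropic, position-dependent diffusion tensor. The propagator at a single sampling interval, however long, always determines the diffusion tensor and hence the spurious force. It determines the true force if and only if the system has no continuous symmetry. In symmetric systems the only ambiguity is a rigid stroboscopic motion, which we classify completely. Without symmetry, and outside a discrete set of sampling intervals, $N$ frames give the force inside the cell with an error of order $N^{-1/2+\epsilon}$ for every $\epsilon>0$.
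\end{abstract}

\maketitle

\section{Introduction}

Forces on colloids and biomolecules are usually inferred from recorded positions. Near a wall or another particle this is delicate, because the diffusion coefficient varies in space and produces a drift of its own. Brettschneider \emph{et al.} \cite{Brett}, following Ref.~\cite{Volpe}, showed experimentally that the \emph{drift method} agrees with the \emph{equilibrium distribution method} once this spurious drift is subtracted. They also noted the price of each method: one needs thermal equilibrium, and the other needs a high sampling rate. Later work has extended the drift method to several dimensions, noisy data and unknown diffusion tensors \cite{Frishman,Serov,Lavaud,Ronceray}, but away from equilibrium it still rests on a short-time expansion.

A driven system that is sampled slowly is covered by neither method. One may fit the exact propagator instead, but this presupposes that different forces give different propagators. This is the \emph{aliasing problem}. For linear systems in unbounded space, uniqueness fails for the drift \cite{Phillips} and even for the diffusion tensor \cite{HansenSargent}. Hansen and Scheinkman observed that detailed balance restores it \cite{HS}, and the nonparametric theory has been built on this case. Gobet, Hoffmann and Rei{\ss} solved the problem on an interval \cite{GHR}. In higher dimensions, Nickl \cite{Nickl} and Alberti \emph{et al.} \cite{Alberti} proved uniqueness, stability and convergence rates for a scalar diffusivity known near the boundary, under detailed balance. A recent result of Yu and Li \cite{YuLi} allows general coefficients, but needs the density throughout a continuous time interval. We know of no earlier uniqueness theorem for general nonconservative forces at one arbitrary sampling interval.

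In this article, we solve the aliasing problem for smooth overdamped systems in a bounded cell. We assume neither detailed balance, nor isotropy, nor knowledge of the friction, nor any bound on the sampling interval. The work is theoretical.

In Section II we explain where the ambiguity of slow sampling comes from. In Section III we specify the systems and the estimator. In Section IV we state three theorems and discuss their consequences, including those for a particle near a wall. Appendix A contains the proofs.

\section{Theory: Force measurements at a finite sampling interval}

An overdamped particle at uniform temperature $T$, with diffusion tensor $D(x)$ and friction tensor $\gamma=k_BT\,D^{-1}$, obeys the It\^o equation
\begin{equation}\label{eq:sde}
dx=b\,dt+\sqrt{2D}\,dW,\qquad b=\gamma^{-1}F+\nabla\cdot D .
\end{equation}
The term $\nabla\cdot D$ is the spurious drift. Its weight, $\alpha=1$ in the notation of Ref.~\cite{Brett}, is fixed by thermodynamics \cite{Lau} and is part of our model. Observables evolve with the generator
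\begin{equation}\label{eq:L}
Lu=D:\nabla\nabla u+b\cdot\nabla u=\nabla\cdot(D\nabla u)+v\cdot\nabla u,
\end{equation}
where $v=\gamma^{-1}F$. Positions recorded at intervals $\tau$ form a Markov chain. Its transition density $p(x,y)$ is the kernel of the \emph{propagator} $P=e^{\tau L}$.

\subsection{Equilibrium distribution and drift methods}

Let $\rho$ be the stationary density and $w=v-D\nabla\ln\rho$ the local mean velocity, so that $\rho w$ is the probability current. Then
\begin{equation}\label{eq:split}
F=k_BT\,\nabla\ln\rho+\gamma w .
\end{equation}
The equilibrium distribution method keeps the first term, and is exact only if $w=0$. The drift method uses
\begin{equation}\label{eq:force}
F=\gamma\,(b-\nabla\cdot D),
\end{equation}
with $b$ and $D$ taken from the mean and the covariance of the displacements. This is exact only as $\tau\to0$. At fixed $\tau$ it has in general a bias, which more data do not remove.

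\subsection{Propagator method}

Equation~(\ref{eq:force}) remains exact if $b$ and $D$ are obtained from the slow modes of $P$ \cite{GHR,Crommelin}. If $Lu=\lambda u$, then $Pu=\mu u$ with $\mu=e^{\tau\lambda}$, so that $u$ and $\mu$ can be measured. Each mode gives, at each point, one linear equation for $D$ and $b$:
\begin{equation}\label{eq:modes}
D:\nabla\nabla u+b\cdot\nabla u=\frac{\ln\mu+2\pi i m}{\tau}\,u .
\end{equation}
Finitely many modes, including generalized ones, suffice to solve for $D$ and $b$ (Lemma~\ref{lem:modes}). The difficulty is the integer $m$, which is unknown and may differ from mode to mode.

\subsubsection{The physical origin of the ambiguity}

A stroboscope shows how much a mode has decayed between two flashes, but not how many full turns its phase has made. Under detailed balance all $\lambda$ are real, and $m=0$. In a driven system the frequencies $\operatorname{Im}\lambda$ are in general unbounded, so that some modes are undersampled at any $\tau$.

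The decay rates $-\re\lambda$, however, are never aliased. The number of modes below a large rate measures the volume of the cell in the metric $D^{-1}$,
\begin{equation}\label{eq:vol}
\Vol(D)=\int_M(\det D)^{-1/2}\,dx .
\end{equation}
If two different tensors explained the same data, their average would have to accommodate the same decaying modes. But averaging strictly reduces $\Vol$, which leaves too little room for them. Appendix A turns this picture into a proof. Once $D$ is fixed, only a flow that preserves it can hide between two frames.

\section{Methods and assumptions}

\subsection{Systems and symmetries}

The cell $M$ is a compact, connected, $d$-dimensional region with smooth boundary. Some or all of its coordinates may be periodic, and the boundary may be empty. A \emph{system} is a pair $(D,F)$ of fields that are smooth ($C^\infty$) on $M$, with $D$ symmetric and positive definite. The walls are reflecting, i.e., no probability flows through them. Two systems are \emph{aliases} if they have the same propagator at the given $\tau$.

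A smooth vector field $K$ tangent to the walls generates a flow $\phi^K_s$ of $M$. A system has a \emph{continuous symmetry} if for some $K\neq0$ this flow preserves the measure $\rho\,dx$, the tensor $D$ and the vector field $w$. An example is a cylindrical cell in which both $D$ and $F$ are axially symmetric.

We denote by $\g$ the set of fields $K$ whose flow leaves the propagator invariant:
\begin{equation}\label{eq:g}
P(u\circ\phi^K_s)=(Pu)\circ\phi^K_s\quad\text{for all }u,\ s .
\end{equation}
This set depends only on $P$. We use for vector fields the scalar product
\begin{equation}\label{eq:prod}
(X,Y)=\int_M\rho\,X\cdot D^{-1}Y\,dx .
\end{equation}
The stationary entropy production rate is then $\sigma=k_B\,(w,w)$ \cite{Seifert}.

\subsection{Estimator}

Fix $\delta>0$ and numbers $B_0,B_1,\dots$. Let $\mathcal K$ be the set of all systems with $D\ge\delta$ and $\|D\|_{C^j}+\|F\|_{C^j}\le B_j$ for every $j$. This set is compact in the $C^\infty$ topology.

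We regard $M$ as a subset of a periodic box, and let $k$ run over the wave vectors of the pair $(x,y)$. For a measure $h$ on $M\times M$ with Fourier coefficients $h_k$, put
\begin{equation}
\|h\|_{-r}^2=\sum_k(1+|k|^2)^{-r}|h_k|^2,\qquad r=d+1 .
\end{equation}
From the positions $x_0,\dots,x_N$ we form the empirical distribution $q_N$ of the pairs $(x_j,x_{j+1})$. Each system predicts for these pairs the density $q(x,y)=\rho(x)p(x,y)$. The estimate $(\hat D,\hat F)$ is a system in $\mathcal K$ that minimizes $\|q-q_N\|_{-r}$. It does not require the integers in Eq.~(\ref{eq:modes}) to be known.

\section{Results and discussion}

The first result holds for every system.

\begin{theorem}\label{th:D}
For every $\tau>0$, aliases have the same diffusion tensor. In particular, the propagator determines the spurious force $\gamma\,\nabla\cdot D$.
\end{theorem}

The second result lists all forces compatible with the data.

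\begin{theorem}\label{th:F}
Let $\tau>0$.

(i) The set $\g$ is a finite-dimensional vector space. Its flows preserve $\rho\,dx$ and are isometries of the friction metric $\gamma$.

(ii) Write $w=w_0+K$, with $K\in\g$ and $w_0$ orthogonal to $\g$. The systems with the same propagator as $(D,F)$ are exactly the systems $(D,F')$ with
\begin{equation}\label{eq:alias}
F'=F+\gamma\,(K'-K),\quad K'\in\g,\quad\phi^{K'}_\tau=\phi^{K}_\tau .
\end{equation}

(iii) The propagator determines $F$ if and only if the system has no continuous symmetry.
\end{theorem}

The only way to hide a force is therefore the wagon-wheel effect: two rigid motions that agree at each frame. The criterion in (iii) does not involve $\tau$. Thus there is no Nyquist frequency for a system without continuous symmetry, however fast it circulates.

The third result concerns finite data. Here $\|\cdot\|$ is the operator norm on $L^2(M)$.

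\begin{theorem}\label{th:rate}
Let the true system belong to $\mathcal K$ and have no continuous symmetry.

(i) For every $\tau>0$, $\hat F\to F$ and $\hat D\to D$ uniformly on $M$, in probability, as $N\to\infty$.

(ii) Let $M'$ be a compact subset of the interior of $M$. There is a set $Z$, with finitely many points in each bounded interval, such that the following holds for $\tau\notin Z$. For every $0<\theta<1$ there is a constant $C$ with
\begin{equation}\label{eq:stab}
\max_{M'}\big(|F'-F|+|D'-D|\big)\le C\,\|P'-P\|^\theta
\end{equation}
for all systems $(D',F')$ in $\mathcal K$. Moreover, for every $\epsilon>0$,
\begin{equation}\label{eq:rate}
\max_{M'}\big(|\hat F-F|+|\hat D-D|\big)=O(N^{-1/2+\epsilon})
\end{equation}
in probability.
\end{theorem}

The exponent $1/2$ is the statistical limit. By Girsanov's formula, even the continuous paths under forces $F$ and $F+sG$ have relative entropy $O(s^2N\tau)$, so that $s\ll N^{-1/2}$ cannot be resolved. Table~\ref{tab} compares the three methods.

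\begin{table}
\caption{\label{tab}Conditions under which each method returns the exact force from unlimited data.}
\begin{ruledtabular}
\begin{tabular}{lll}
Method & Force & Interval\\
\hline
Equilibrium distribution & conservative & any\\
Corrected drift & any & $\tau\to0$\\
Propagator & any\footnote{Bounded cell; up to Eq.~(\ref{eq:alias}) for symmetric systems.} & any\\
\end{tabular}
\end{ruledtabular}
\end{table}

As an application, consider the geometry of Ref.~\cite{Brett} with an added lateral drive, such as a shear flow. The particle moves at heights $z_1\le z\le z_2$ above a wall, with $z_1>0$, in a cell of lateral period $\ell$. The force and $D=\operatorname{diag}(D_\parallel,D_\parallel,D_\perp)$ depend only on $z$. An isometric flow preserves the distance from the boundary, and hence $z$. It therefore translates each plane, and the Killing equation makes the translation independent of $z$. So $\g$ consists of the uniform lateral velocities. By Theorems~\ref{th:D} and \ref{th:F}, the normal force, both diffusion coefficients and the correction $\gamma_\perp\,dD_\perp/dz$ are determined at every frame rate. Each lateral force component is determined up to a multiple of $\gamma_\parallel(z)\,\ell/\tau$, which corresponds to one extra period per frame.

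The theorems also determine the dissipation. By Eq.~(\ref{eq:prod}),
\begin{equation}
\sigma=k_B\,(w_0,w_0)+k_B\,(K,K),
\end{equation}
and the first term is common to all aliases. Without continuous symmetry, the propagator fixes $\sigma$ itself, whereas the time asymmetry of the sampled sequence gives only a lower bound \cite{Roldan}. If the sampled sequence is reversible, $q(x,y)=q(y,x)$, then the time-reversed system, with velocity $-w$, is an alias. Hence $w\in\g$ and $\phi^w_{2\tau}$ is the identity. Such a system is either at equilibrium or in a rigid motion that repeats every two frames.

No calibration of the clock is needed for the force. Replacing $D$ by $cD$ at fixed $F$ multiplies $L$ by $c$, so an error in $\tau$ rescales $D$ and leaves $F$ unchanged.

The boundedness of the cell cannot simply be dropped, as an example of the type known from Ref.~\cite{HansenSargent} shows. In the whole plane take $b=-Ax$, with
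\begin{equation}
A=\begin{pmatrix}a&2\omega\\-\omega/2&a\end{pmatrix},\qquad
D=\begin{pmatrix}a&3\omega/4\\3\omega/4&a\end{pmatrix}.
\end{equation}
Since $A+A^{T}=2D$, the stationary covariance is the identity and the propagator depends only on $e^{-\tau A}$. This matrix is the same for $\omega=0$ and $\omega=2\pi/\tau$. Both tensors $D$ are positive if $a\tau>3\pi/2$, and they differ. Linear models in unbounded space thus have an ambiguity that no confined system shares.

\section{Conclusions}

For a confined Brownian particle, the force and its spurious correction can be measured without equilibrium and without fast sampling. The only exception is a rigid stroboscopic motion of a continuously symmetric system, and even then the diffusion tensor is unambiguous.

The results have limits. We assume exact positions and smooth coefficients. Since $D$ must be positive, the zero of $D_\perp$ at contact has to be excluded by a minimal gap. The constants in Theorem~\ref{th:rate} depend on the system and deteriorate when $\tau$ exceeds the relaxation times of the modes used, so fast sampling remains statistically useful. We do not improve the finite-smoothness rates known for the reversible models of Refs.~\cite{GHR,Alberti}, and we have not studied the computational cost of the estimator.

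\appendix

\section{Mathematical description of aliasing: decay rates, isometries and stability}

In this Appendix we first collect the classical facts that we need, and then prove the three theorems in order.

\subsection{Generator and propagator}

The operator $L$ acts on $\{u\in H^2(M):n\cdot D\nabla u=0\}$, where $n$ is the normal to the wall. A \emph{root space} is a generalized eigenspace. We use the following results.

(F1) $L$ has compact resolvent and generates an analytic semigroup. The operator $(1-L)^{-j}$ maps $L^2$ boundedly into $H^{2j}$. For $t>0$, $e^{tL}$ is of trace class, has dense range, and has a smooth, strictly positive kernel on $M\times M$. The invariant density $\rho$ is unique, smooth and positive. On $\mathcal K$, all derivatives of $p$ and $\rho$ are uniformly bounded, and $P$ and $q$ depend continuously on the system. These are standard consequences of elliptic regularity, the maximum principle and the perturbation theory of sectorial forms \cite{Taylor,Kato}.

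(F2) The trace of a trace-class operator is the sum of its eigenvalues, counted with algebraic multiplicity (Lidskii's theorem \cite{Simon}).

(F3) For every system, reversible or not \cite{Greiner,Gilkey},
\begin{equation}\label{eq:heat}
\lim_{t\to0}\,(4\pi t)^{d/2}\tr e^{tL}=\Vol(D).
\end{equation}

(F4) The root functions of $L$ span a dense subspace of $L^2$ \cite{Agmon,DS}. This holds whenever the resolvent lies in a Schatten class of order $s$ and is $O(1/|z|)$ along rays that cut the plane into angles smaller than $\pi/s$. Here any $s>d/2$ will do, and so will any ray other than the negative real axis.

Stationarity gives $\nabla\cdot(\rho w)=0$ in $M$ and $n\cdot w=0$ on the walls. With the scalar product of $L^2(\rho\,dx)$, integration by parts gives
\begin{equation}\label{eq:form}
\langle f,-Lu\rangle=\int_M\rho\,\big(\nabla\bar f\cdot D\nabla u-\bar f\,w\cdot\nabla u\big)\,dx .
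\end{equation}
The last term is antisymmetric, so that
\begin{equation}\label{eq:Q}
\re\langle u,-Lu\rangle=Q_D(u):=\int_M\rho\,\nabla\bar u\cdot D\nabla u\,dx .
\end{equation}
Conversely, every smooth triple $(\rho,D,w)$ with $\rho>0$ normalized, $D>0$, $\nabla\cdot(\rho w)=0$ and $n\cdot w=0$ defines a system through Eq.~(\ref{eq:split}). By Eq.~(\ref{eq:form}), a diffeomorphism of $M$ that transports the measure $\rho\,dx$, the tensor $D$ and the field $w$ yields another system. The generators of the two systems are conjugate under the diffeomorphism.

For $\mu\neq0$, let $E_\mu$ be the root space of $P$. It is finite-dimensional and invariant under every $e^{tL}$. Hence it lies in the domain of $L$, and $P=e^{\tau L}$ holds on it as a matrix identity. It follows that $E_\mu$ is the sum of the root spaces of $L$ with $e^{\tau\lambda}=\mu$. The same argument applies to $e^{tL}$ for any $t>0$.

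\subsection{Uniqueness of the diffusion tensor}

\emph{Proof of Theorem~\ref{th:D}.} Let $e^{\tau L_1}=e^{\tau L_2}=P$. The two systems have the same $\rho$, since it is the unique invariant density of $P$. Enumerate the root spaces of $P$ with nonzero eigenvalue as $E_1,E_2,\dots$. Let $\mu_j$ be their eigenvalues and $m_j$ their dimensions, and put $\kappa_j=-\tau^{-1}\ln|\mu_j|$. Each $E_j$ is invariant under both generators, and every eigenvalue of $L_1$ or $L_2$ on $E_j$ has real part $-\kappa_j$. By (F2) and the triangle inequality,
\begin{equation}\label{eq:low}
\tr e^{tL_i}\le\sum_jm_je^{-t\kappa_j},\qquad i=1,2,\quad t>0 .
\end{equation}

Let $V_j=E_1+\dots+E_j$ and $V_0=\{0\}$. Choose an orthonormal basis $e_{j1},\dots,e_{jm_j}$ of the orthogonal complement of $V_{j-1}$ in $V_j$. All the $e_{jk}$ together form an orthonormal family in $L^2(\rho\,dx)$. Since $V_j$ and $V_{j-1}$ are invariant,
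\begin{equation}
\sum_k\langle e_{jk},L_ie_{jk}\rangle=\tr L_i|_{V_j}-\tr L_i|_{V_{j-1}}=\tr L_i|_{E_j}.
\end{equation}
Taking real parts and using Eq.~(\ref{eq:Q}), we get $\sum_kQ_{D_i}(e_{jk})=m_j\kappa_j$ for both values of $i$. Now $Q_D$ is linear in $D$. For $\bar D=(D_1+D_2)/2$ we therefore have
\begin{equation}\label{eq:mean}
\frac1{m_j}\sum_kQ_{\bar D}(e_{jk})=\kappa_j .
\end{equation}

Let $\bar L$ be the generator of the equilibrium system $(\rho,\bar D,0)$. Then $-\bar L$ is the self-adjoint operator of the form $Q_{\bar D}$ on $H^1$, and this space contains every $e_{jk}$. We apply Jensen's inequality to the average in Eq.~(\ref{eq:mean}), and then to the spectral measure of each $e_{jk}$, as in Peierls' inequality:
\begin{equation}
m_je^{-t\kappa_j}\le\sum_ke^{-tQ_{\bar D}(e_{jk})}\le\sum_k\langle e_{jk},e^{t\bar L}e_{jk}\rangle .
\end{equation}
Since $e^{t\bar L}$ is a positive operator, the sum over $j$ of the right-hand side is at most its trace. With Eq.~(\ref{eq:low}), this gives
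\begin{equation}
\tr e^{tL_i}\le\tr e^{t\bar L}\qquad\text{for all }t>0 .
\end{equation}
Letting $t\to0$ and using (F3), we find $\Vol(D_i)\le\Vol(\bar D)$ for $i=1,2$.

On the other hand, $\ln\det$ is strictly concave on positive matrices, so $(\det D)^{-1/2}$ is strictly convex. If $D_1$ and $D_2$ differed at one point, they would differ on an open set, and then
\begin{equation}
\Vol(\bar D)<\tfrac12\big[\Vol(D_1)+\Vol(D_2)\big].
\end{equation}
This is a contradiction, so $D_1=D_2$. \hfill$\square$

\subsection{Classification of the aliases}

\emph{Proof of Theorem~\ref{th:F}.} For $K$ tangent to the walls, write $U^K_su=u\circ\phi^K_s$. For smooth $u$,
\begin{equation}
\frac{d}{ds}U^K_{-s}PU^K_su=U^K_{-s}\,[P,K\cdot\nabla]\,U^K_su .
\end{equation}
Thus $K\in\g$ if and only if $K\cdot\nabla$ commutes with $P$ on smooth functions. In particular, $\g$ is a vector space.

\emph{Step 1: aliases differ by an element of $\g$.} By Theorem~\ref{th:D}, an alias has a triple $(\rho,D,w')$. Its generator $L'$ has the same domain as $L$, and $L'-L=(w'-w)\cdot\nabla$. The field $w'-w$ is tangent to the walls. Both generators commute with $P$, and so their difference does on the common domain. This domain is dense in $H^1$, the operator $P$ is bounded on $H^1$ and on $L^2$, and $(w'-w)\cdot\nabla$ is bounded from $H^1$ to $L^2$. The commutation therefore extends to $H^1$, and $w'-w\in\g$.

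\emph{Step 2: the flows of $\g$ are isometries.} Let $\phi=\phi^X_s$ with $X\in\g$. By Eq.~(\ref{eq:g}), the system transported by $\phi$ is an alias. Theorem~\ref{th:D} and Step 1 give
\begin{equation}\label{eq:push}
\phi_*(\rho\,dx)=\rho\,dx,\quad\phi_*D=D,\quad\phi_*w-w\in\g .
\end{equation}
So $X$ is a Killing field of $\gamma$. On a connected manifold such fields form a space of dimension at most $d(d+1)/2$. This proves (i).

\emph{Step 3: $w_0$ is invariant.} Conjugation by $\phi$ preserves the property~(\ref{eq:g}), so $\phi_*\g=\g$. By Eq.~(\ref{eq:push}), $\phi_*$ preserves the scalar product~(\ref{eq:prod}) and maps the affine space $w+\g$ onto itself. It therefore fixes the unique element of least norm in that space, which is $w_0$. Hence the generator $L_0$ of the system $(\rho,D,w_0)$ commutes with every flow of $\g$.

\emph{Step 4: factorization.} For any $K'\in\g$, the triple $(\rho,D,w_0+K')$ is a system by Step 2, and its generator is $L_0+K'\cdot\nabla$. Differentiating in $t$ and using Step 3 shows that
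\begin{equation}\label{eq:fact}
e^{t(L_0+K'\cdot\nabla)}=U^{K'}_te^{tL_0}.
\end{equation}
By Step 1, every alias is of this form. Since $e^{\tau L_0}$ has dense range, such a system has propagator $P=U^K_\tau e^{\tau L_0}$ exactly when $U^{K'}_\tau=U^K_\tau$. With Eq.~(\ref{eq:split}), this proves (ii).

\emph{Step 5: the symmetry criterion.} Suppose that a distinct alias exists, so that $\g\neq\{0\}$. If $K\neq0$, its flow preserves $\rho\,dx$, $D$, $w_0$ and $K$ itself, and is a continuous symmetry. If $K=0$, then $w=w_0$, and any nonzero element of $\g$ generates one.

Conversely, the isometries of a compact Riemannian manifold, with or without boundary, form a compact Lie group \cite{MS,Chen}. The symmetries of $(\rho,D,w)$ form a closed subgroup. If there is a continuous symmetry, this subgroup has positive dimension and so contains a circle. Scale the generator $X$ of this circle so that $\phi^X_\tau$ is the identity. As in Eq.~(\ref{eq:fact}), the system $(\rho,D,w+X)$ has propagator $U^X_\tau P=P$. It is a distinct alias, which proves (iii). \hfill$\square$

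\subsection{Stability}

The idea of using finitely many modes to avoid degenerate points comes from Ref.~\cite{Alberti}, where it is applied to gradients in the self-adjoint case. We need second derivatives as well. A similar rank condition, for densities at different times, appears in Ref.~\cite{YuLi}.

Let $V^R$ be the sum of the root spaces of $L$ with $\re\lambda>-R$. It is finite-dimensional, and it has a real basis $u_1,\dots,u_J$ because $L$ is real.

\begin{lemma}\label{lem:modes}
For large $R$, the matrix $\mathsf A(x)$ whose $j$th row lists the first and second derivatives of $u_j$ has full column rank $d(d+3)/2$ in a neighborhood of $M'$.
\end{lemma}

\emph{Proof.} Let $f$ be smooth with compact support in the interior. By (F4), $(1-L)^jf$ is an $L^2$ limit of combinations of root functions. The operator $(1-L)^{-j}$ preserves each root space. By (F1), $f$ is thus a limit of such combinations in $H^{2j}$, and in $C^2$ if $j$ is large.

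Given $x\in M'$, apply this to functions $f$ that equal, near $x$, the monomials of degree one and two centered at $x$. For some $R$ the rank is then full at $x$, and hence near $x$. Finitely many such neighborhoods cover $M'$, and $V^R$ increases with $R$. \hfill$\square$

Fix such an $R$, with no eigenvalue on the line $\re\lambda=-R$. Let $\lambda_1,\dots,\lambda_m$ be the distinct eigenvalues with $\re\lambda>-R$. None of these choices involves $\tau$. We define $Z$ as the set of $\tau>0$ for which $e^{\tau\lambda_a}=e^{\tau\lambda_c}$ for some $a\neq c$. It is a finite union of arithmetic progressions.

\emph{Proof of Eq.~(\ref{eq:stab}).} By Theorem~\ref{th:F}, no other system has propagator $P$. By compactness and (F1), $\|P'-P\|$ is bounded away from zero on the part of $\mathcal K$ outside any neighborhood of the true system. It therefore suffices to treat $L'$ close to $L$.

Since $\tau\notin Z$, we can choose small closed discs around the $\lambda_a$ with three properties. They lie in $\re\lambda>-R$, the map $\lambda\mapsto e^{\tau\lambda}$ is injective near each of them, and their images $O_a$ are disjoint. Let $\Lambda(z)$ be the inverse of this map near $\bigcup_aO_a$, and let $\Gamma$ be the boundary of this union. The contour $\Gamma$ avoids the spectrum of $P$.

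We claim that, for $L'$ close to $L$, every eigenvalue $\lambda'$ of $L'$ with $\re\lambda'\ge-R$ lies inside one of the discs. For an eigenfunction $u'$ normalized in $L^2(dx)$, integration by parts gives
\begin{align}
\delta\|\nabla u'\|^2&\le R+\|v'\|_\infty\|\nabla u'\|,\nonumber\\
|\operatorname{Im}\lambda'|&\le\|v'\|_\infty\|\nabla u'\| .
\end{align}
Also $\re\lambda'\le0$ by Eq.~(\ref{eq:Q}). Along any sequence $L'\to L$, a subsequence of $\lambda'$ therefore converges, while $u'$ converges weakly in $H^1$ and strongly in $L^2$. The limit is a weak eigenpair of $L$ with $\re\lambda\ge-R$. Its eigenvalue is one of the $\lambda_a$, which proves the claim.

Consequently, $\Lambda(e^{\tau\lambda'})=\lambda'$ whenever $e^{\tau\lambda'}$ lies inside $\Gamma$. For $u\in V^R$ we then have
\begin{align}
u'&:=\frac1{2\pi i}\oint_\Gamma(z-P')^{-1}u\,dz,\nonumber\\
L'u'&=\frac1{2\pi i}\oint_\Gamma\Lambda(z)\,(z-P')^{-1}u\,dz .
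\end{align}
With $P$ in place of $P'$, the same integrals give $u$ and $Lu$. The resolvent identity yields, for $u=u_j$,
\begin{equation}
\|u'-u\|_{L^2}+\|L'u'-Lu\|_{L^2}\le C\|P'-P\| .
\end{equation}
In the interior, $(L'-L)u=L'(u-u')+(L'u'-Lu)$ as differential expressions. Multiply by a test function $f$ of compact support in the interior, and integrate the first term by parts twice. This gives
\begin{equation}\label{eq:weak}
\Big|\int f\,(L'-L)u_j\,dx\Big|\le C\,\|P'-P\|\,\|f\|_{H^2}.
\end{equation}

Now $(L'-L)u_j=(D'-D):\nabla\nabla u_j+(b'-b)\cdot\nabla u_j$. Let $\eta$ be a smooth cutoff that equals one near $M'$ and is supported where $\mathsf A$ has full rank. Let $g$ be $\eta$ times any component of $D'-D$ or $b'-b$. The left inverse $(\mathsf A^T\mathsf A)^{-1}\mathsf A^T$ gives
\begin{equation}
g=\sum_jc_j\,(L'-L)u_j,
\end{equation}
with smooth, compactly supported $c_j$ that do not depend on $L'$. By Eq.~(\ref{eq:weak}), $\|g\|_{H^{-2}}\le C\|P'-P\|$.

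All Sobolev norms of $g$ are bounded on $\mathcal K$. For $1+d/2<s<l$, Sobolev embedding and interpolation between $H^{-2}$ and $H^l$ give
\begin{equation}
\|g\|_{C^1}\le C\|g\|_{H^s}\le C_l\,\|P'-P\|^{(l-s)/(l+2)} .
\end{equation}
The exponent tends to one as $l\to\infty$. This controls $D'-D$, its divergence and $b'-b$ on $M'$. Equation~(\ref{eq:force}) then gives Eq.~(\ref{eq:stab}). \hfill$\square$

\subsection{Statistical error}

\emph{Proof of Theorem~\ref{th:rate}(i) and Eq.~(\ref{eq:rate}).} A measurable minimizer exists because $\mathcal K$ is compact and the criterion is continuous. Let $\hat q$, $\hat\rho$, $\hat p$ and $\hat P$ refer to it.

The true kernel $p$ is bounded below. By Doeblin's theorem, the chain forgets its initial state geometrically fast and uniformly. Each Fourier coefficient of $q_N-q$ therefore has mean square at most $C/N$, with $C$ independent of $k$ and of the starting point. Since $r>d$, the weights are summable and $\mathbb E\|q_N-q\|_{-r}^2\le C/N$. For $h=\hat q-q$, the minimizing property gives
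\begin{equation}
\|h\|_{-r}\le2\|q_N-q\|_{-r}=O(N^{-1/2})
\end{equation}
in probability.

The region $M\times M$ is Lipschitz, so $h$ has an extension $\tilde h$ to the box with $\|\tilde h\|_{H^r}\le C\|h\|_{H^r}$. By duality and interpolation, for any $l>r$,
\begin{align}
\|h\|_{L^2}^2=\int_{M\times M}h\,\tilde h&\le C\|h\|_{-r}\|h\|_{H^r}\nonumber\\
&\le C_l\,\|h\|_{-r}\|h\|_{L^2}^{1-r/l}\|h\|_{H^l}^{r/l}.
\end{align}
The last factor is bounded by (F1). Hence $\|h\|_{L^2}\le C_l\|h\|_{-r}^{l/(l+r)}$.

Finally, $\hat\rho-\rho=\int h\,dy$ and $\rho\,(\hat p-p)=h-(\hat\rho-\rho)\,\hat p$. Since $\rho$ is bounded below and $\hat p$ is bounded above,
\begin{equation}
\|\hat P-P\|\le\|\hat p-p\|_{L^2}\le C\|h\|_{L^2}=O\big(N^{-l/(2l+2r)}\big)
\end{equation}
in probability. For any $\tau$, compactness of $\mathcal K$ and the uniqueness in Theorem~\ref{th:F} now give part (i). For $\tau\notin Z$, inserting this bound into Eq.~(\ref{eq:stab}), with $l$ large and $\theta$ close to one, gives Eq.~(\ref{eq:rate}). \hfill$\square$

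\end{document}
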